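\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\let\pa=\partial \let\na=\nabla \let\ep=\epsilon \let\ls=\lesssim \let\La=\Lambda
\newcommand{\PP}{\mathbb P}\newcommand{\cS}{\mathcal S}\newcommand{\cN}{\mathcal N}\newcommand{\cB}{\mathcal B}
\newcommand{\dv}{\operatorname{div}}\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\y}{\mathsf y}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The oblique transition threshold for the 3D Kolmogorov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 3D Navier--Stokes equations near the Kolmogorov flow $(\cos y,0,0)$ at small viscosity $\nu$. For $0\le s\le1$, we prove that the flow is asymptotically stable under perturbations of size $c\nu^{5/4-s/3}$ in $H^6_{x,z}H^s_y$, provided that their streamwise average is of size at most $c\nu^{3/2}$. The exponent is sharp: there are perturbations of size $M\nu^{5/4-s/3}$, with zero streamwise average, that generate a linearly unstable streak. For $s=0$ we obtain the exponent $5/4$ that Chapman predicted for oblique transition in a shear flow with a nondegenerate extremum. For $s=1$ the exponent is $11/12$.
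\end{abstract}
\maketitle

\section{Introduction}
We study the Navier--Stokes equations with Kolmogorov forcing,
\[
\pa_t\mathbf v+\mathbf v\cdot\na\mathbf v+\na p-\nu\Delta\mathbf v=\nu Ue_1,\qquad \dv\mathbf v=0,\qquad U(y)=\cos y,
\]
on a fixed torus with periods $2\pi/\alpha$, $2\pi$, $L_z$ in $x,y,z$. We assume $\alpha>1$, so that the steady state $Ue_1$ is linearly stable.

Let $\PP$ be the Leray projection. For a divergence-free field $w(y,z)$, set
\[
\cB(w)u=\PP(w\cdot\na u+u\cdot\na w),\qquad L_w=-\nu\Delta+\cB(Ue_1+w).
\]
The perturbation $u=\mathbf v-Ue_1$ solves
\begin{equation}\label{NS}
\pa_tu+L_0u=-\PP(u\cdot\na u),\qquad u|_{t=0}=u_{in}.
\end{equation}
The datum is always divergence free with $\int u_{in}=0$. We write $\bar u$ for the average in $x$ and $u_{\neq}=u-\bar u$.

The rolls $(\bar u^2,\bar u^3)$ produce a streak $\bar u^1$ which is $\nu^{-1}$ times larger. In the standard picture, transition starts when this streak becomes linearly unstable. The rolls may be present initially, or they may be created by the interaction of $x$-dependent waves. The second route is called oblique transition \cite{SH}, and it raises the following question.

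\smallskip
{\it For which $\beta$ does every perturbation with $\bar u_{in}=0$ and size $\ll\nu^\beta$ decay without creating an unstable streak?}
\smallskip

Chapman \cite{Ch} studied both routes by formal asymptotics, for waves of fixed horizontal wavenumber measured by their energy. For plane Poiseuille flow, with the unstable wall modes discarded, he predicted the exponent $3/2$ for initial rolls and $5/4$ for oblique waves. Both differ from the Couette value $1$ because of the extremum of the profile. The Kolmogorov flow has this feature and no walls.

The rigorous results do not separate the two routes. For 3D Couette flow, stability holds at size $\nu^{3/2}$ by \cite{BGM}, and at size $\nu$ in $H^2$ by \cite{WZ,CWZ}. For 3D Kolmogorov flow, the best published result that we know is that of Li, Wei and Zhang \cite{LWZ}, at size $\nu^{7/4}$ in $H^2$. The same exponent is obtained for plane Poiseuille flow in \cite{CDLZ}.

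We answer the question for the Kolmogorov flow. As in the work of Masmoudi and Zhao \cite{MZ} on 2D Couette flow, extra regularity is required only in the directions parallel to the shear layers.

\begin{theorem}\label{thm1}
There are $c_0,c,C,\nu_0>0$, depending only on the torus, with the following property. Let $\nu\le\nu_0$ and $0\le s\le1$, and assume that
\[
\ep:=\nu^{s/3}\|(u_{in})_{\neq}\|_{H^6_{x,z}H^s_y}\le c_0\nu^{5/4},\qquad \|\bar u_{in}\|_{H^6_zL^2_y}\le c_0\nu^{3/2}.
\]
Then the Leray solution of \eqref{NS} is unique and smooth for $t>0$. It satisfies $\|u(t)\|_{L^2}\le Cc_0\nu^{1/2}$, it tends to $0$ in $L^2$, and
\[
\|e^{c\nu^{1/2}t}u_{\neq}\|_{L^\infty_tL^2\cap L^2_tL^2}\le C\nu^{-1/2}\ep,\qquad
\|e^{c\nu^{1/2}t}\na u^2_{\neq}\|_{L^2_tL^2}\le C\nu^{-3/8}\ep .
\]
For every $t\ge\nu^{-5/9}$, the spectrum of $-L_{\bar u(t)}$ on fields with zero $x$-average lies in $\{\re\lambda\le-c\nu^{1/2}\}$.
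\end{theorem}

\begin{theorem}\label{thm2}
There are $M,\tau_*>0$ such that, for all small $\nu$, there is a smooth datum with
\[
\bar u_{in}=0,\qquad \|u_{in}\|_{H^6_{x,z}H^s_y}\le M\nu^{5/4-s/3}\quad\text{for all }s\in[0,1],
\]
whose solution is global and for which $-L_{\bar u(\tau_*/\nu)}$ has an eigenvalue with $\re\lambda\ge\nu^{1/2}$ on the mode $e^{i\alpha x}$.
\end{theorem}

So the oblique threshold in $H^6_{x,z}H^s_y$ is exactly $5/4-s/3$. In particular, smooth oblique perturbations of size $c\nu^{11/12}$, which is much larger than $\nu$, are stable.

Here is the origin of the exponent. A wave of size $\ep$ in $L^2$, tilted against the shear, grows by a factor $\nu^{-1/3}$ and then lives for a time $\nu^{-1/3}$. Its Reynolds stress creates rolls of size $\nu^{-1}\ep^2$, and hence a streak of size $\nu^{-2}\ep^2$. Near an extremum of $U$, such a streak competes with the enhanced dissipation rate $\nu^{1/2}$. The two balance at $\ep=\nu^{5/4}$.

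Up to the time $\nu^{-5/9}$ we use the key idea of \cite{MZ}. We prove space-time estimates for the linear flow with rough data, and we insert the nonlinearity in Duhamel's formula in an $L^1_t$ norm. Inviscid damping of $u^2$ pays for the derivative in $u^2\pa_yu$, and enhanced dissipation controls the horizontal transport terms. After this time $u_{\neq}$ is smaller than any power of $\nu$, and what remains is the linear stability of the streak.

Several tools are adapted from earlier work. The norm $Y$ below and the corrector in Lemma \ref{frozen} are modelled on the unknowns of \cite{WZ}. Freezing the streak on time intervals comes from \cite{CWZ}. The compactness argument and the weights in Lemma \ref{oneD} follow \cite{WZZ,IIJ,BCJ}. The role of the layer at the extremum was identified in \cite{Ch}. All the estimates that we need are proved below.

\begin{remark}
Sharpness is meant in the sense of secondary instability of the streak, as in \cite{Ch}. We make no claim about turbulence. In fact the solution in Theorem \ref{thm2} has a shorter period in $x$ than the torus, which excludes the unstable mode. The index $6$ has not been optimized.
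\end{remark}

\section{Linear enhanced dissipation and inviscid damping}
We write $\|\cdot\|$ for the $L^2$ norm and $k,l$ for the Fourier variables of $x,z$. Let $m=\max\{1,\sqrt{k^2+l^2}\}$ and
\[
\|u\|_Y=\|\langle k\rangle u^1\|+\|mu^2\|+\|mu^3\|,\qquad \|u\|_{Y^j}=\|m^ju\|_Y .
\]
The projection $\PP$ is bounded on $Y^j$. If $\dv u=0$, then $\|\na u^2\|\ls\|u\|_Y$. If also $\bar u=0$, then $\|u\|_Y$ is equivalent to the Hilbert norm $(\|\na u^2\|^2+\|mu^3\|^2)^{1/2}$, which we use for energy estimates. We set
\[
[u]=\nu^{3/8}\|m^{1/2}\na u^2\|+\nu^{1/2}\|mu\|_Y+\nu^{5/6}\|\na u\|_Y,
\]
and, for functions of $(y,z)$,
\[
\|w\|_*=\|w\|_{W^{1,\infty}}+\|\pa_zw\|_{W^{1,\infty}},\qquad \|w\|_Z=\|w\|_{H^1}+\|\pa_zw\|_{H^1}.
\]
The constant $\eta>0$ is small and fixed, $\nu$ is small, and $a=\eta\nu^{1/2}/2$.

In this section we work on one mode $k\ge\alpha$. Thus $\na=(ik,\pa_y,\pa_z)$, and we put
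\[
\|F\|_{-1}=\|\na\Delta^{-1}F\|,\qquad h=(\nu/k)^{1/2},\qquad \La=m^{-2}\pa_z,\qquad \zeta=u^3-\La\pa_yu^2 .
\]
For a smooth real function $W(y,z)$ we write $L_W$ for $L_{We_1}$.

\begin{lemma}\label{lin}
The solution $u=e^{-tL_0}u_0$ satisfies
\begin{gather}
\|e^{at}[u]\|_{L^2_t}\ls\min\{\|u_0\|_Y,\ \nu^{1/3}\|m^2\na u_0\|\},\label{lin1}\\
\|e^{at}\na u^2\|_{L^2_tL^2}\ls\|\Delta u_0^2\|.\label{lin2}
\end{gather}
\end{lemma}

\begin{lemma}\label{frozen}
Let $\|W\|_*\le\eta^2(\nu k)^{1/2}$. Then $-L_W$ has no spectrum in $\{\re\lambda\ge-\eta(\nu k)^{1/2}\}$, and for $|\re\lambda|\le\eta(\nu k)^{1/2}$,
\[
kh^{4/3}\|u\|_Y+\nu\|\na u\|_Y\ls\|(\lambda+L_W)u\|_Y .
\]
\end{lemma}

\begin{lemma}\label{moving}
On a time interval, let $w=We_1+b$ satisfy $\|W\|_*\le\min\{1,\eta^2(\nu k)^{1/2}\}$, $\|b\|_Z\le C_1\nu^{77/72}$, and
\begin{equation}\label{slow}
\|W(t)-W(t')\|_Z\le C_1\big(\nu^{7/24}\tau^{35/36}+\nu^{19/24}\tau^{3/8}\big),\qquad\tau=\nu|t-t'|\le1 .
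\end{equation}
If $\nu\le\nu_0(C_1)$, the solution of $\pa_tu+L_{w(t)}u=f$ with zero initial value satisfies
\[
\nu\|e^{at}\na u\|_{L^2_tY}\ls\|e^{at}f\|_{L^2_tY},
\]
and $-L_{w(t)}$ has no spectrum in $\{\re\lambda\ge-a\}$.
\end{lemma}

We first record the equations. Let $V=U+W$, $\lambda=-ikc$ and $H=V-c+ih^2\Delta$. The equation $(\lambda+L_W)u=ikf$, with $\dv f=0$, reads
\begin{equation}\label{sys}
Hu^j=\pa_jP+f^j\quad(j=2,3),\qquad \Delta P=2(V_yu^2+V_zu^3).
\end{equation}
Applying $\Delta$ to the equation for $u^2$ gives
\begin{equation}\label{OS}
H\Delta u^2+Uu^2=2\pa_y(W_zu^3)+J+\Delta f^2,
\end{equation}
where $J=\pa_y(W_yu^2)-\pa_z(W_zu^2)-\na W\cdot\na u^2$. Applying $\pa_y$ instead gives
\begin{equation}\label{press}
m^2P=H\pa_yu^2-V_yu^2-2W_zu^3-\pa_yf^2,
\end{equation}
and therefore
\begin{equation}\label{Sq}
H\zeta=-\La(V_yu^2+2W_zu^3)+[\La,W]\pa_yu^2+f^3-\La\pa_yf^2 .
\end{equation}
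The operators $\La$ and $1+\pa_z\La$ are convolutions on $\mathbb R_z$ with $-\frac12\operatorname{sgn}(z)e^{-k|z|}$ and $\frac k2e^{-k|z|}$. Hence $\|m[\La,W]\|\ls k^{-1}\|W_z\|_\infty$. From \eqref{sys} we also get, when $\|\na W\|_\infty\le1$,
\begin{equation}\label{en}
\re\langle L_Wu,u\rangle_Y\ge\nu\|\na u\|_Y^2-C\|u\|_Y^2 .
\end{equation}

The three lemmas rest on one-dimensional estimates, which are proved in the Appendix. Fix $l$ and $c\in\mathbb R$, and define
\begin{gather*}
d^2=h+\min\{|1-|c||,1\},\qquad\sigma=(hd)^{2/3},\qquad\rho^2=h+U'^2+\min\{|U-c|,1\},\\
N(\psi)=\|\na\psi\|+\|\psi/\rho\|,\qquad \cS(\psi)=\sigma^{1/2}d^{-1}\|\rho\psi\|+h\|\na\psi\|,\\
\gamma_0=(1+md)^{-1/2},\qquad\gamma=\gamma_0+h/\sigma .
\end{gather*}
Note that $h\le\sigma\le d^2\ls\rho^2$ and $d\sigma^{-3/2}=h^{-1}$. Let $N^*$ be the norm dual to $N$.

\begin{lemma}\label{oneD}
Let $H=U-c+e+ih^2\Delta$, where $e\in\mathbb C$, $|e|\le\eta h$, and $h$ is small. Uniformly in $c$ and $m\ge\alpha$:
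\begin{enumerate}
\item[(a)] $\cS(H^{-1}(\rho F+G))\ls d\sigma^{-1/2}\|F\|+h^{-1}\|G\|_{-1}$;
\item[(b)] $\cS(H^{-1}\psi)\ls\gamma N(\psi)$ and $\|H^{-1}U'\psi\|\ls d\sigma^{-1/2}\gamma N(\psi)$;
\item[(c)] $N(\phi)\ls N^*(\Delta\phi+H^{-1}U\phi)$;
\item[(d)] if $e\in i[0,\eta h]$, then $\int_{\mathbb R}\big(\sigma\|H^{-1}f\|^2+h^2\|\na H^{-1}f\|^2\big)dc\ls\|f\|^2$.
\end{enumerate}
\end{lemma}

By complex conjugation, (b) also holds for $H^*$. By duality,
\begin{equation}\label{dual}
N^*(H^{-1}(\rho F+G))\ls\gamma\big(d\sigma^{-1/2}\|F\|+h^{-1}\|G\|_{-1}\big).
\end{equation}

\begin{proof}[Proof of Lemma \ref{frozen}]
Let $\delta=\|W\|_*\le\eta^2kh$ and $|\im c|\le\eta h$. In this proof $H=V-c+ih^2\Delta$, and $N$ is defined with $\rho^2=h+U'^2+\min\{|V-\re c|,1\}$.

{\it Step 1: localization.} We claim that
\begin{equation}\label{loc1}
h^{1/2}\|\theta\|+h^{1/3}\|U'\theta\|+h\|\na\theta\|\ls N(\psi)+h^{-1/2}\|F\|+h^{-1}\|G\|_{-1}
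\end{equation}
if $H\theta=\psi+F+G$, and that
\begin{equation}\label{loc2}
N(\phi)+h\|\na\Delta\phi\|\ls h^{-1}\|G\|_{-1}\qquad\text{if }H\Delta\phi+U\phi=G .
\end{equation}
Choose $\chi\in C_c^\infty(-1,1)$ with $\sum_j\chi(\cdot-j)^2=1$, and put $\chi_j=\chi(W/(\eta h)-j)$. Then $|\na\chi_j|\ls\eta k$. Let $H_j=U-c_j+ih^2\Delta$ with $c_j=\re c-j\eta h$. On the support of $\chi_j$ we have $|H-H_j|\le2\eta h$, and $\rho$ is comparable to the weight associated with $c_j$. So $N(\psi)^2$ is comparable to the sum of the squared $N$-norms of the $\chi_j\psi$. Writing $[\Delta,\chi_j]\theta=\dv(\theta\na\chi_j)+\na\chi_j\cdot\na\theta$, we get
\[
\sum_j\|[\Delta,\chi_j]\theta\|_{-1}^2\ls\eta^2\|\na\theta\|^2,\qquad\sum_j\|\chi_jG\|_{-1}^2\ls\|G\|^2_{-1}.
\]
Now $H_j(\chi_j\theta)=\chi_jH\theta+E_j(\theta)$, where $E_j(\theta)=(H_j-H)\chi_j\theta+ih^2[\Delta,\chi_j]\theta$. Apply Lemma \ref{oneD}(a),(b), and sum the squares in $j$ and $l$. The errors $E_j$ contribute $C\eta(h^{1/2}\|\theta\|+h\|\na\theta\|)$, which is absorbed. This proves \eqref{loc1}.

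For \eqref{loc2}, let $q=\Delta\phi$. By \eqref{loc1}, $h^{1/2}\|q\|+h\|\na q\|\ls N(\phi)+h^{-1}\|G\|_{-1}$. Moreover,
\[
(\Delta+H_j^{-1}U)(\chi_j\phi)=[\Delta,\chi_j]\phi+H_j^{-1}(\chi_jG+E_j(q)).
\]
Lemma \ref{oneD}(c) and \eqref{dual} give $N(\phi)\ls h^{-1}\|G\|_{-1}+\eta N(\phi)$, and \eqref{loc2} follows.

Differentiating in $z$ and absorbing $W_z\theta$, we also deduce from \eqref{loc1} that, for $G=0$,
\begin{equation}\label{loc3}
h^{1/2}\|m\theta\|+h^{1/3}\|mU'\theta\|+h\|m\na\theta\|\ls kN(\psi)+N(\pa_z\psi)+h^{-1/2}\|mF\| .
\end{equation}

{\it Step 2: the corrector.} The term $\pa_y(W_zu^3)$ in \eqref{OS} is too large to be treated as a force, so we remove its singular part. Let $n=N(u^2)$ and
\[
\psi=-\La u^2,\qquad\theta=H^{-1}\psi,\qquad\xi=H^{-1}(W_z\psi),\qquad r=u^3-U'\theta .
\]
Since $\rho(y,z')^2\le(1+k|z-z'|)\rho(y,z)^2$, the kernel formulas give $kN(\psi)+N(\pa_z\psi)\ls n$. Hence the left side of \eqref{loc3} is $\ls n$. Also $N(W_z\psi)\ls\eta^2hn$, so $N(\xi)\ls\eta^2n$ by \eqref{loc1}.

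Next, $H(W_z\theta-\xi)=ih^2(\dv(\theta\na W_z)+\na W_z\cdot\na\theta)$, so \eqref{loc1} gives $\|W_z\theta-\xi\|\ls\delta n/k$. Therefore $E=W_zu^3-U'\xi$ satisfies
\[
\|E\|\ls\eta^2h(n+\|mr\|).
\]
Using $U''=-U$, we find from \eqref{OS} that
\[
(H\Delta+U)(u^2+\xi)=2\pa_yE+J+\Delta(W_z\psi)-[\Delta,W]\xi+\Delta f^2 .
\]
By \eqref{loc2}, $n\ls h^{-1}\|f\|_Y+\eta^2(n+\|mr\|)$.

Finally, write $r=\La\pa_y(u^2+2\xi)+r_1$. From \eqref{Sq} and $H\pa_y\xi=\pa_y(W_z\psi)-V_y\xi$, we obtain
\begin{align*}
Hr_1={}&-\La\big(W_y(u^2-2\xi)+2E+2\pa_y(W_z\psi)\big)+[\La,W]\pa_y(u^2+2\xi)\\
&-ih^2[\Delta,U']\theta+f^3-\La\pa_yf^2 .
\end{align*}
Thus $\|mHr_1\|\ls\|f\|_Y+hn+\eta^2h\|mr\|$, and \eqref{loc3} gives $\|mr\|\ls h^{-1}\|f\|_Y+n+\eta^2\|mr\|$. For small $\eta$ we conclude that $n+\|mr\|\ls h^{-1}\|f\|_Y$.

{\it Step 3: conclusion.} We now have $\|u\|_Y\ls n+\|mr\|+\|mU'\theta\|\ls h^{-4/3}\|f\|_Y$. So \eqref{Sq} has the form $H\zeta=U'\psi+F$ with $\|mF\|\ls h^{-1/3}\|f\|_Y$. The right side of \eqref{OS} obeys the same bound in $\|\cdot\|_{-1}$. By \eqref{loc3}, \eqref{loc2} and $\|\Delta u^2\|^2\le\|\na u^2\|\|\na\Delta u^2\|$,
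\[
\|\na u\|_Y\ls\|m\na\zeta\|+\|\Delta u^2\|\ls h^{-2}\|f\|_Y .
\]
This is the stated estimate.

For $W=0$, the functions $\phi=u^2$ and $q=\Delta\phi$ evolve by
\begin{equation}\label{evol}
\pa_tq+ikU(q+\phi)=\nu\Delta q,\qquad \pa_t\zeta+ikU\zeta-\nu\Delta\zeta=-ik\La U'\phi .
\end{equation}
Pairing the first equation with $q+\phi$ gives
\begin{equation}\label{cas}
\tfrac d{dt}(\|q\|^2-\|\na\phi\|^2)=-2\nu(\|\na q\|^2-\|q\|^2).
\end{equation}
Both brackets are comparable to their first terms, because $m\ge\alpha>1$. Hence $-L_0$ has no eigenvalue with $\re\lambda\ge0$. The operators $L_{\vartheta W}$, $0\le\vartheta\le1$, are bounded perturbations of $-\nu\Delta$, and no eigenvalue can enter the strip $|\re\lambda|\le\eta(\nu k)^{1/2}$. The spectral statement follows by continuity in $\vartheta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lin}]
Fix $l$. By Lemma \ref{frozen} we may define $\hat f(c)=ik\int_0^\infty e^{(a+ikc)t}f\,dt$ for $f=\phi,\zeta$. Then $\|e^{at}f\|_{L^2_t}=(2\pi k)^{-1/2}\|\hat f\|_{L^2_c}$. With $e=ia/k$, the equations \eqref{evol} become
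\[
\Delta\hat\phi+H^{-1}U\hat\phi=H^{-1}q_0,\qquad\hat\zeta=H^{-1}\zeta_0-\La H^{-1}U'\hat\phi .
\]

{\it Data in $Y$.} Let $\theta_1,\theta_2,\theta_3$ be the images under $H^{-1}$ of $\pa_y\phi_0$, $-m\phi_0$, $m\zeta_0$. Put
\[
B(c)=\sum_j\big(\sigma^{1/2}\|\theta_j\|+h\|\na\theta_j\|\big),\qquad\Theta=\|\theta_1\|+\|\theta_2\| .
\]
Lemma \ref{oneD}(d) gives $\|B\|_{L^2_c}\ls\|u_0\|_Y$. Since $\Theta\le B\min\{\sigma^{-1/2},(mh)^{-1}\}$, we have
\[
\gamma^2\Theta\ls\gamma_0^2\sigma^{-1/2}B,\qquad\gamma\Theta\ls\gamma_0\sigma^{-1/2}B .
\]
Commuting $\pa_y$ with $H$ gives $H^{-1}q_0=\pa_y\theta_1+m\theta_2+H^{-1}U'\theta_1$. Hence $\|H^{-1}q_0\|\ls h^{-1}B$ by (a). Since $d\sigma^{-1/2}\gamma\ge1$, \eqref{dual} and (c) give $N(\hat\phi)\ls d\sigma^{-1/2}\gamma\Theta$. Therefore
\[
N(\hat\phi)\ls\gamma_0d\sigma^{-1}B,\qquad\gamma N(\hat\phi)\ls\gamma_0^2d\sigma^{-1}B .
\]
Now use (b), together with $\gamma_0^2\le\min\{(md)^{-1},(md)^{-1/3}\}$ and $d\ge h^{1/2}$. We obtain
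\begin{gather*}
m^{1/2}\|\na\hat\phi\|\ls h^{-3/4}B,\qquad \|\Delta\hat\phi\|+m^2\|\hat\zeta\|\ls h^{-1}B,\\
m\|\na\hat\zeta\|\ls(h^{-1}+h^{-5/3}m^{-1/3})B .
\end{gather*}
Multiply by $k^{-1/2}$ and use $m\ge k$. The three factors are then at most $C\nu^{-3/8}$, $C\nu^{-1/2}$ and $C\nu^{-5/6}$. This is the first bound in \eqref{lin1}.

{\it Data in $H^1$.} Continue $q$ to $t<0$ by solving its equation with $-\nu$ in place of $\nu$. By \eqref{cas}, $\nu\|\na q\|^2_{L^2(t<0;L^2)}\ls\|q_0\|^2$. On the whole time line, $q$ solves the original equation with force $-2\nu1_{t<0}\Delta q$. So \eqref{loc2} and Plancherel's theorem give
\[
k^{1/2}\|e^{at}\na\phi\|_{L^2_tL^2}+\nu^{1/2}\|e^{at}\na q\|_{L^2_tL^2}\ls\|q_0\|,
\]
which contains \eqref{lin2}. Since $N(\psi)\ls d^{-1/2}\|\na\psi\|$ and $N(U'\psi)\ls\|\na\psi\|$, part (b) gives
\begin{equation}\label{sq2}
h^{1/3}\|H^{-1}U'\psi\|+h\|\na H^{-1}U'\psi\|\ls\|\na\psi\| .
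\end{equation}
We apply this to $\psi=\hat\phi$. For the gradient of $H^{-1}\zeta_0$ we use (d). For its $L^2$ norm, we have $\|H^{-1}\zeta_0\|\ls h^{-1/3}d^{-5/6}\|\na\zeta_0\|$ when $|c|\le3$, and $\|H^{-1}\zeta_0\|\ls|c|^{-1}\|\zeta_0\|$ otherwise. Both factors are in $L^2_c$. As $\|\na\zeta_0\|+m^{-1}\|q_0\|\ls\|\na u_0\|$, we obtain
\[
\nu^{1/6}\|e^{at}mu\|_{L^2_tY}+\nu^{1/2}\|e^{at}\na u\|_{L^2_tY}\ls\|m^2\na u_0\| .
\]
Together with \eqref{lin2}, this gives the second bound in \eqref{lin1}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{moving}]
If $\nu k^2$ exceeds a large constant, both statements follow from \eqref{en} and \eqref{A3}. So let $k\ls\nu^{-1/2}$, which means $\nu\ls h^{4/3}$.

Divide time into intervals $I_n$ of length $t_0=(\nu k)^{-1/2}\log^2\nu$, with left endpoints $t_n$. By \eqref{slow}, $W$ varies by $O(h^{4/3+1/36}\log^2\nu)$ in $Z$ over three consecutive intervals.

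Let $u_n$ solve $\pa_tu_n+L_{W(t_n)}u_n=1_{I_n}f$ and vanish before $t_n$. By Plancherel's theorem, $u_n$ satisfies the estimate of Lemma \ref{frozen} in $L^2_t$, with any weight $e^{a't}$, $0\le a'\le\eta(\nu k)^{1/2}$. Let $\chi_n(t)$ equal $1$ for $t\le t_{n+2}$ and $0$ for $t\ge t_{n+3}$, with $|\chi_n'|\le1$. Then
\[
(\pa_t+L_{w(t)})\sum\chi_nu_n=f+\sum\chi_n'u_n+\sum\chi_n\cB\big(w(t)-W(t_n)e_1\big)u_n .
\]
Measure the two errors in $e^{-at}L^2_tY$, relative to $f$. The first is $O(\nu^{-1}e^{-\frac\eta2\log^2\nu})$, by the estimate with the largest $a'$. The second is $O(h^{1/36}\log^2\nu+\nu^{5/72})$, by \eqref{A3}. A Neumann series gives the space-time estimate.

Finally, $\|\cB(b)(\lambda+L_W)^{-1}\|_{Y\to Y}\ls\nu^{5/72}$ in the strip. The spectral statement follows by deforming $b$ to $0$.
\end{proof}

\section{Nonlinear enhanced dissipation and inviscid damping}
Let $|\cdot|_r$ be the norm of $L^2_yH^r_z$. We put
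\[
R=\overline{u_{\neq}\otimes u_{\neq}},\qquad\|u\|_{\cN^j}=\|[m^ju]\|_{L^2_t},\qquad T_1=\nu^{-5/9}.
\]
Decompose the mean flow as $\bar u=We_1+b$, where $b(0)=\bar u_{in}$, $W(0)=0$ and
\begin{equation}\label{mean}
\pa_tb-\nu\Delta b=-\PP(b\cdot\na b+\dv R),\qquad\pa_tW-\nu\Delta W=-U'b^2-b\cdot\na W .
\end{equation}
Both $b$ and $W$ have mean zero. The nonzero modes solve
\begin{equation}\label{neq}
\pa_tu_{\neq}+L_0u_{\neq}=-\cB(We_1)u_{\neq}-\cB(b)u_{\neq}-\PP(u_{\neq}\cdot\na u_{\neq})_{\neq}.
\end{equation}
The product estimate \eqref{A1} and Cauchy--Schwarz in time give the basic inequality
\begin{equation}\label{bil}
\|u\cdot\na v\|_{L^1_tY^j}\ls\nu^{-29/24}\|u\|_{\cN^j}\|v\|_{\cN^j},\qquad j=2,3 .
\end{equation}
Here $\frac{29}{24}=\frac38+\frac56$ comes from $u^2\pa_yv$, while the horizontal terms cost only $\nu^{-7/6}$. A weight $e^{at}$ may be put on either factor.

The estimate \eqref{A1} also gives, by contraction, a local solution in $C_tY^3$ with $\na u\in L^2_tY^3$. This solution belongs to $L^2_tL^\infty$. By Serrin's criterion it is smooth for $t>0$, agrees with every Leray solution, and continues as long as this norm is finite.

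The next proposition is stated so that it serves for both theorems.

\begin{proposition}\label{main}
Let $M\ge1$ and $k_*\in\alpha\mathbb N$. Let $u_{in}$ be $2\pi/k_*$-periodic in $x$, with $\ep\le M\nu^{5/4}$ and $\|\bar u_{in}\|_{Y^3}\le M\nu^{3/2}$. Put
\[
v=e^{-tL_0}(u_{in})_{\neq},\qquad\mu=\|\bar u_{in}\|_{Y^3}+\|\langle\pa_z\rangle^4v^3\|^2_{L^2_tL^2}.
\]
There are $c_1,C$, independent of $M$ and $k_*$, with the following property. If $\mu\le c_1k_*^{1/2}\nu^{3/2}$ and $\nu\le\nu_0(M,k_*)$, then the solution is global, and:
\begin{enumerate}
\item[(i)] $\|e^{at}(u_{\neq}-v)\|_{\cN^2}\le C_M\nu^{1/24}\ep$ on $[0,T_1]$;
\item[(ii)] $\|W(t)\|_*\le C\mu/\nu+C_M\nu^{13/24}$ for all $t$;
\item[(iii)] the hypotheses of Lemma \ref{moving} hold for $t\ge T_1-1$ and $k\ge k_*$;
\item[(iv)] $\|e^{at}\na u_{\neq}\|_{L^2(T_1,\infty;Y)}\le C\nu^{-3/2}\ep$, and $\|u_{\neq}(t)\|_{H^6}\le\nu^{10}e^{-at/4}$ for $t\ge T_1/2$.
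\end{enumerate}
\end{proposition}

We need two lemmas on the mean flow. The first concerns the force $F=-(\PP\dv R)^2$ acting on $b^2$.

\begin{lemma}\label{stress}
We have $F=\Delta^{-1}\pa_y\pa_z^2R^{33}+F'$, where
\begin{gather*}
|\Delta^{-1}\pa_y\pa_z^2R^{33}|_2\ls\|\langle\pa_z\rangle^4u^3_{\neq}\|^2,\qquad |F'|_2\ls\|m^{5/2}\na u^2_{\neq}\|\,\|mu_{\neq}\|_{Y^2},\\
|F|_{7/2}\ls\|mu_{\neq}\|_{Y^2}\|mu_{\neq}\|_{Y^3}.
\end{gather*}
\end{lemma}
\begin{proof}
The formula holds with $F'=-\Delta^{-1}\pa_y\pa_z^2R^{22}+\Delta^{-1}\pa_z(\pa_y^2-\pa_z^2)R^{23}$. On a mode $l\ne0$, the operator $\Delta^{-1}\pa_y$ maps $L^1_y$ to $L^2_y$ with norm $O(|l|^{-1/2})$. We estimate $R^{22}$ and $R^{33}$ in $L^1_y$ and $R^{23}$ in $L^2_y$. For the latter we use $\|\phi\|_{L^\infty_y}\ls m^{-1/2}\|\na\phi\|$ on the factor $u^2$. The bounds follow from the inequality $\|fg\|_{H^r_z}\ls\|f\|_{H^r_z}\|g\|_{H^1_z}+\|f\|_{H^1_z}\|g\|_{H^r_z}$.
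\end{proof}

\begin{lemma}\label{zero}
Suppose that $\|\bar u_{in}\|_{Y^3}+\|\dv R\|_{L^1(0,T;Y^3)}\le C_1\nu^{31/24}$, and let $\nu$ be small. Then on $[0,T]$,
\begin{equation}\label{bb}
\|b\|_{L^\infty_tY^3}+\nu^{1/2}\|\na b\|_{L^2_tY^3}\ls C_1\nu^{31/24},\qquad\|b\cdot\na b\|_{L^1_tY^3}\ls C_1^2\nu^{19/12}.
\end{equation}
For $r\in\{2,\frac72\}$, let $\beta_r(t)=|\bar u^2_{in}|_r+\int_0^t|F|_r\,dt'+C_1^2\nu^{19/12}$. Then
\begin{equation}\label{WW}
|b^2|_r+t^{-1}|W|_r+(\nu/t)^{1/2}|\na W|_r+\nu\big||\na|^{7/4}W\big|_r\ls\beta_r(t).
\end{equation}
If $\beta_2\le C_1\nu^{3/2}$, then \eqref{slow} holds, with a constant depending on $C_1$.
\end{lemma}
\begin{proof}
By \eqref{A1} and Poincar\'e's inequality, $\|b\cdot\na b\|_{Y^3}\ls\|\na b\|^2_{Y^3}$. The energy estimate for the heat equation and a continuity argument give \eqref{bb}. Duhamel's formula then gives $|b^2|_r\ls\beta_r$.

Next, $|b\cdot\na W|_r\ls\|b\|_{Y^3}\,||\na|^{7/4}W|_r$. On functions of mean zero, $\||\na|^pe^{\tau\Delta}\|$ is integrable over $\tau>0$ for $p<2$. As $\|b\|_{Y^3}\ll\nu$, we get $||\na|^{7/4}W|_r\ls\beta_r/\nu$. The force in the equation for $W$ is then $O(\beta_r)$ in $|\cdot|_r$, which gives the rest of \eqref{WW}.

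For \eqref{slow}, split $W=W_1+W_2$ according to the two forces in \eqref{mean}. Since $\pa_yb^2=-\pa_zb^3$, the first force is $O(\nu^{31/24})$ in $Z$. So $\||\na|^{35/18}W_1\|_Z\ls\nu^{7/24}$. The second force is $O(\nu^{43/24})$ in $|\cdot|_2$, so
\begin{equation}\label{W2}
\big||\na|^{7/4}W_2\big|_2\ls\nu^{19/24}.
\end{equation}
Duhamel's formula between $t'$ and $t$, together with $\|(e^{\tau\Delta}-1)w\|\le\tau^{p/2}\||\na|^pw\|$, gives the two terms of \eqref{slow}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Split the datum at the frequency $|D_y|=\nu^{-1/3}$, and use one of the two bounds in \eqref{lin1} for each part. This gives $\|e^{at}v\|_{\cN^3}\ls\ep$.

{\it Step 1: the interval $[0,T_1]$.} On $[0,t]$, $t\le T_1$, let
\[
E_2(t)=\|e^{at'}u_{\neq}\|_{\cN^2},\qquad E_3(t)=\|u_{\neq}\|_{\cN^3}.
\]
Assume that $E_2+E_3\le K\nu^{5/4}$, where $K\ge M$ will be chosen below. By \eqref{bil}, Lemma \ref{zero} applies with $C_1=CK^2$. By Lemma \ref{stress},
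\begin{equation}\label{beta}
\beta_{7/2}(t)\ls M\nu^{3/2}+\nu^{-1}E_2E_3(t)+K^4\nu^{19/12}\le C_K\nu^{3/2}.
\end{equation}
We have $\|m^{1/2}\na b^2\|^2\ls\|b\|_Y\|\na b\|_Y$, and the same with $m^3b$ in place of $b$. Hence \eqref{bb} gives
\[
\|b\|_{\cN^3}\le C_K\big(1+\nu^{1/8}T_1^{1/4}\big)\nu^{31/24}\le\nu^{5/4}.
\]
By \eqref{WW} and Agmon's inequality in $y$,
\begin{gather*}
\|W\|_{L^\infty_yH^3_z}\le C_K\nu^{5/4}t^{3/4},\qquad|\pa_yW|_3\le C_K\nu t^{1/2},\\
\|W\|_{L^\infty_yH^4_z}\ls(t/\nu)^{1/2}\beta_{7/2}(t).
\end{gather*}

Apply Duhamel's formula to \eqref{neq}. By \eqref{lin1} and Minkowski's inequality, it suffices to bound the force in $L^1_tY^j$. The last two terms of \eqref{neq} contribute $C_K\nu^{1/24}E_j$, by \eqref{bil}. The first two terms of \eqref{A2} contribute
\[
C_K\big(\nu^{3/4}T_1^{5/4}+\nu^{5/8}T_1\big)E_j\le C_K\nu^{1/24}E_j .
\]
For $j=2$ there is nothing else. So $E_2\ls\ep$, and $\|e^{at}(u_{\neq}-v)\|_{\cN^2}\le C_K\nu^{1/24}\ep$.

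For $j=3$, the last term of \eqref{A2} remains, and we get
\[
E_3(t)\ls\ep+\int_0^t(t'/\nu)^{1/2}\beta_{7/2}(t')\|mu_{\neq}(t')\|_{Y^2}\,dt' .
\]
Here the exponential weight in $E_2$ is used:
\[
\int_0^t(t'/\nu)^{1/2}\|mu_{\neq}\|_{Y^2}\,dt'\ls\nu^{-1}a^{-1}E_2\ls M\nu^{-1/4}.
\]
By \eqref{beta}, $\beta_{7/2}\ls M\nu^{3/2}+M\nu^{1/4}E_3$. Gronwall's lemma gives $E_3\le CM^2e^{CM^2}\nu^{5/4}$, with $C$ independent of $K$. Choosing $K=K(M)$ large closes the bootstrap on $[0,T_1]$ and proves (i).

By (i) and Lemma \ref{stress}, $\beta_2(T_1)\le C\mu+C_M\nu^{37/24}$. Since $\|W\|_*\ls||\na|^{7/4}W|_2$, we obtain (ii) on $[0,T_1]$.

These bounds give $\int_{t-1}^t\|u\|_\infty^2\le C_M\nu$. By Lemma \ref{reg}, $\|u_{\neq}(t)\|_{H^6}\le C_M\nu^{-3}e^{-at/2}$ on $[T_1/2,T_1]$. As $aT_1\simeq\nu^{-1/18}$, this is at most $\frac12\nu^{10}e^{-at/4}$.

{\it Step 2: later times.} Assume that $\|u_{\neq}\|_{H^6}\le\nu^{10}e^{-at/4}$ on $[T_1/2,T]$. The contribution of this interval to the hypotheses of Lemma \ref{zero} is negligible. So \eqref{bb}, \eqref{slow} and (ii) hold up to $T$. If $c_1$ is small, (ii) gives $\|W\|_*\le\eta^2(\nu k_*)^{1/2}$.

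Since $|b\cdot\na b|_1\ls\|b\|_{Y^3}\|\na b\|_{Y^3}$, Duhamel's formula from the time $T_1/2$ gives, for $t\ge T_1-1$,
\[
\|b(t)\|_Z\le C_M\big((\nu T_1)^{-1/2}\nu^{31/24}+\nu^{19/12}\big)\le C_M\nu^{77/72}.
\]
Thus (iii) holds up to $T$.

Let $\chi(t)$ increase from $0$ to $1$ on $[T_1-1,T_1]$, and apply Lemma \ref{moving} to $\chi u_{\neq}$. By periodicity, only modes with $|k|\ge k_*$ occur. The nonlinear term is absorbed, because $\|u_{\neq}\cdot\na u_{\neq}\|_Y\ls\|u_{\neq}\|_{H^6}\|\na u_{\neq}\|_Y$. Hence
\[
\|e^{at}\na u_{\neq}\|_{L^2(T_1,T;Y)}\ls\nu^{-1}\|e^{at}u_{\neq}\|_{L^2(T_1-1,T_1;Y)}\ls\nu^{-3/2}\ep .
\]
Lemma \ref{reg} now gives $\|u_{\neq}\|_{H^6}\le C_M\nu^{-4}e^{-at/2}$, which improves the assumption. So the solution is global, and (ii)--(iv) hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $M=1$ and $k_*=\alpha$. By \eqref{lin1}, $\mu\ls c_0\nu^{3/2}$, so the proposition applies when $c_0$ is small. Take $c=\eta/4$.

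The $L^2_t$ bounds follow from (i) and (iv), since $e^{-aT_1/2}$ is smaller than any power of $\nu$. The $L^\infty_t$ bound follows from Lemma \ref{reg} and the inequality for $u_{\neq}$ in its proof. The bound on $\|u\|$ follows from these, (ii) and \eqref{bb}. The spectral statement follows from (iii) and Lemma \ref{moving}. Finally, the energy inequalities for \eqref{mean} and Poincar\'e's inequality give $b\to0$ and then $W\to0$.
\end{proof}

\section{Sharpness of the threshold}
We first find a streak of size $\nu^{1/2}$ which is unstable. We then construct oblique waves that generate it.

\begin{lemma}\label{unst}
There are a real trigonometric polynomial $g_0(z)$, with mean zero and period $L_z/2$, and numbers $\omega_0\in\mathbb C$ and $0<r\le\frac12\im\omega_0$, with the following property. For every $K_1$ there is $\kappa>0$ such that, if $k=\alpha$, $W=\delta g$ and
\[
\|g\|_*\le K_1,\qquad\|g(0,\cdot)-g_0\|_{C^1}\le\kappa,\qquad h/\kappa\le\delta\le\kappa,
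\]
then $-L_W$ has an eigenvalue in the disc $D=\{-ik(1+\delta\omega):|\omega-\omega_0|<r\}$, and $\|(\lambda+L_W)^{-1}\|_{Y\to Y}\ls\delta^{-1}$ on $\pa D$.
\end{lemma}
\begin{proof}
{\it Step 1: the limit equation.} For $\im\omega>0$, consider
\begin{equation}\label{ode}
(I\Pi')'=k^2I\Pi,\qquad I(z)=(\omega-g_0(z))^{-3/2}.
\end{equation}
A periodic solution exists exactly when the monodromy matrix for $(\Pi,I\Pi')$ has trace $2$. First let $g_0=\pm1$ on the two halves of a period $L_z/2$, and put $I_\pm=(\omega\mp1)^{-3/2}$. The trace over this period is
\[
2+\sinh^2(kL_z/4)\,(I_++I_-)^2/(I_+I_-).
\]
It equals $2$ at $\omega=i/\sqrt3$, where $I_+=-I_-$. The Fej\'er means of this step function converge boundedly almost everywhere, so their traces converge locally uniformly in $\omega$.

By Hurwitz's theorem, we can take for $g_0$ a Fej\'er mean for which \eqref{ode} has a periodic solution $\Pi_0\ne0$ at some $\omega_0$ with $\im\omega_0>0$. The trace over the period $L_z$ is analytic and tends to $2\cosh(kL_z)$ at infinity. So we can choose $r$ such that \eqref{ode} has no nonzero $L_z$-periodic solution for $0<|\omega-\omega_0|\le r$.

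{\it Step 2: an a priori bound.} Let $c=1+\delta\omega$ with $|\omega-\omega_0|\le r$. In this proof $\rho^2=1-U+\delta$, and $N$ is defined with this weight. Then $|V-c|\simeq\rho^2$, $|\na V|\ls\rho$ and $|\rho'|\ls1$.

Let $\ell(\cdot)=\im(\cdot)+\vartheta\re(\cdot)$. For a small fixed $\vartheta>0$ we have $\ell(c-V)\gtrsim\rho^2$, and hence
\[
\ell(-\langle H\theta,\theta\rangle)\gtrsim\|\rho\theta\|^2+h^2\|\na\theta\|^2 .
\]
Pairing with $\rho^{2j+2}\theta$ instead produces a commutator which is absorbed, since $h\ll\delta$. Thus, for $H$ and for $H^*$,
\begin{equation}\label{wt}
\|\rho^{j+2}H^{-1}F\|\ls\|\rho^jF\|\quad(j=0,-1,-2),\qquad\|\rho^2\na H^{-1}\psi\|\ls N(\psi).
\end{equation}
The second bound follows from the first by differentiating the equation.

Let $\phi=u^2$. Equation \eqref{OS} can be written as
\[
(\Delta+1)\phi+H^{-1}\phi=H^{-1}(\dv E+E'),
\]
where $|E|\ls\delta|u^3|+|\na f^2|+\delta|\phi|+h^2|\na\phi|$ and $|E'|\ls\delta|\na\phi|$. Pair this with $\phi$, and put $\theta=H^{-1}\phi$. By the coercivity of $\ell$ and $\alpha>1$, the left side controls $\|\na\phi\|^2+\|\rho\theta\|^2+h^2\|\na\theta\|^2$. This quantity controls $N(\phi)^2$, because
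\[
\|\phi/\rho\|^2=\langle H\theta,\rho^{-2}\phi\rangle\ls(\|\rho\theta\|+h\|\na\theta\|)N(\phi).
\]
By \eqref{wt}, the right side is $\ls N(\phi)(\|\rho^{-2}E\|+\|E'/\rho\|)$. The terms of $E$ and $E'$ that contain $\phi$ contribute $\delta^{1/2}N(\phi)^2$ and are absorbed. Applying \eqref{wt} also to \eqref{Sq} and to its $z$-derivative, we conclude that
\begin{equation}\label{gard}
N(u^2)+\|mu^3\|\ls\delta^{-1}\|f\|_Y+\|\delta\rho^{-2}u^3\| .
\end{equation}

{\it Step 3: passage to the limit.} Consider a sequence with $\kappa\to0$ and $\omega$ convergent. Put $y=\delta^{1/2}\y$. Suppose that $N(u^2)+\|mu^3\|\ls\delta^{1/4}$, and that
\[
(f^2,f^3)=(0,\delta F(\y,z))+o(\delta^{5/4})\quad\text{in }Y,\qquad F\in C_c^\infty .
\]
Along a subsequence, $\delta^{-1/2}u^2\rightharpoonup\Phi$ and $u^3\rightharpoonup\Psi$, where $\pa_\y\Phi$, $\Phi/\langle\y\rangle$ and $\Psi$ are in $L^2$. Also $(V-c)/\delta\to Q=g_0-\omega-\y^2/2$ locally uniformly. By \eqref{press}, $P/\delta$ converges in distributions to some $\Pi$. From \eqref{sys} and \eqref{press},
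\[
\pa_\y\Pi=0,\qquad Q\Psi=\Pi'+F,\qquad m^2\Pi=Q\pa_\y\Phi+\y\Phi-2g_0'\Psi .
\]
Hence $\pa_\y(\Phi/Q)=k^2Q^{-2}\Pi-\pa_z(Q^{-2}\Pi')+2g_0'Q^{-3}F$. Now $\Phi/Q\to0$ as $|\y|\to\infty$, and $\int Q^{-2}d\y=\pi I/\sqrt2$. Integrating in $\y$ gives
\begin{equation}\label{lim}
\frac\pi{\sqrt2}\big((I\Pi')'-k^2I\Pi\big)=2g_0'\int Q^{-3}F\,d\y .
\end{equation}

{\it Step 4: the bound on $\pa D$.} If it fails, there is a sequence as in Step 3 with $|\omega-\omega_0|=r$, $F=0$ and $N(u^2)+\|mu^3\|=\delta^{1/4}$. Then \eqref{lim} gives $\Pi=0$, and so $\Psi=0$.

Let $\tilde u=u^3-H^{-1}f^3=u^3+o(\delta^{1/4})$. By \eqref{sys},
\[
H(\pa_y\tilde u-\pa_zu^2)=-V_y\tilde u+W_zu^2-\pa_zf^2 .
\]
So \eqref{wt} gives $\|\pa_y\tilde u\|\ls\delta^{-1/4}$ and $\|m\tilde u\|\ls\delta^{1/4}$. Thus $\tilde u$ is bounded in $H^1$ in the variables $(\y,z)$, and it tends to $0$ in $L^2_{loc}$. Since $\delta\rho^{-2}\ls\langle\y\rangle^{-2}$, we get $\|\delta\rho^{-2}u^3\|=o(\delta^{1/4})$. This contradicts \eqref{gard}.

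{\it Step 5: the eigenvalue.} Suppose that, along a sequence with $\kappa\to0$, there is no eigenvalue in $D$. By the maximum principle, the resolvent bound holds at $\omega_0$. Solve with $(f^2,f^3)=(0,\delta F)$, and use \eqref{gard} and Step 3. We find that \eqref{lim} is solvable at $\omega_0$ for every $F$. Multiplying by $\Pi_0$ gives $\iint g_0'\Pi_0Q^{-3}F=0$ for every $F$. This is impossible, since $g_0'\Pi_0\not\equiv0$.
\end{proof}

\begin{lemma}\label{wave}
Fix $k\ge\alpha$ and $l>0$. There is a smooth $\phi_0(y)$, with $\|\phi_0\|_{H^{1+s}}\ls\nu^{5/4-s/3}$ for $0\le s\le1$, which has the following property. The linear solution with $u^2(0)=\re(\phi_0e^{ikx})\cos lz$ and $\zeta(0)=0$ has $\zeta=\re(\zeta_l(t,y)e^{ikx})\sin lz$, where
\[
\|\zeta_l\|_{L^2_tL^2}\simeq\nu^{3/4},\qquad\|U\zeta_l\|_{L^2_tL^2}\ls\nu^{11/12}.
\]
The constants may depend on $k$ and $l$.
\end{lemma}
\begin{proof}
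Let $\mathsf w(\mathsf t,\y)$ solve $\pa_{\mathsf t}\mathsf w-ik\y\mathsf w=\pa_\y^2\mathsf w$ on $\mathbb R$. Its Fourier transform in $\y$ is
\[
\tilde{\mathsf w}(\mathsf t,\xi)=\tilde{\mathsf w}_0(\xi-k\mathsf t)\,e^{-(\xi^3-(\xi-k\mathsf t)^3)/(3k)} .
\]
Choose $0\ne\tilde{\mathsf w}_0\in C_c^\infty(-2,-1)$. Then $\mathsf w$ is a Schwartz function in $\y$ which decays exponentially in time, and $\mathsf m(\mathsf t)=\tilde{\mathsf w}(\mathsf t,0)$ is a nonzero function in $C_c^\infty(0,\infty)$.

Let $w$ be the periodization in $y$ of $\nu^{3/4}\mathsf w(\nu^{1/3}t,\nu^{-1/3}(y-\frac\pi2))$. Put $\phi^{a}=(\Delta+1)^{-1}w$ and $\phi_0=\phi^a(0)$. The function $w(0)$ has norm $\simeq\nu^{11/12}$ and frequencies $\simeq\nu^{-1/3}$, which gives the bound on $\phi_0$.

We have $U(y)=-(y-\frac\pi2)+O(|y-\frac\pi2|^3)$. Therefore $\Delta\phi^a=w-\phi^a$ solves the first equation of \eqref{evol} up to an error $O(\nu^{13/12})$ in $L^1_tL^2$; the largest part of the error is $\pa_t\phi^a$. By \eqref{lin2} and Duhamel's formula, $\|\phi-\phi^a\|_{L^2_tH^1}\ls\nu^{13/12}$.

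Let $G=(\Delta+1)^{-1}\delta_{\pi/2}$. We compare Fourier coefficients, using that $|\tilde{\mathsf w}(\mathsf t,\nu^{1/3}n)-\mathsf m(\mathsf t)|\ls e^{-\mathsf t}\min\{1,\nu^{1/3}|n|\}$. This gives
\[
\phi=\nu^{13/12}\mathsf m(\nu^{1/3}t)G(y)+O(\nu^{13/12})\quad\text{in }L^2_tH^1 .
\]
By \eqref{sq2}, the remainder contributes $O(\nu^{11/12})$ to $\zeta_l$ in $L^2_tL^2$. The main term contributes, after the transform in time with $a=0$,
\[
\nu^{3/4}\varphi(\nu^{-1/3}c)\,\theta_c,\qquad\theta_c=H^{-1}(U'G),
\]
where $\varphi$ is a fixed nonzero Schwartz function.

By \eqref{sq2}, $\|\theta_c\|\ls\nu^{-1/6}$ and $\|\na\theta_c\|\ls\nu^{-1/2}$. Pairing the equation with $(U-c)\theta_c$ and taking real parts gives $\|(U-c)\theta_c\|\ls1$. These estimates yield the two upper bounds.

For the lower bound, let $\chi=\chi_0(\nu^{-1/3}(y-\frac\pi2))$, where $\chi_0\ge0$ is a bump function. Since $U'G\ne0$ at $\pi/2$, for $|c|\ls\nu^{1/3}$ we have
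\[
\nu^{1/3}\ls|\langle U'G,\chi\rangle|=|\langle\theta_c,H^*\chi\rangle|\ls\nu^{1/2}\|\theta_c\| .
\]
Integration in $c$ gives $\|\zeta_l\|_{L^2_tL^2}\gtrsim\nu^{3/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $g_0=-\sum_l\gamma_l\cos2l(z-z_l)$, a finite sum with $\gamma_l>0$ and $l\in(2\pi/L_z)\mathbb N$.

We first compute the streak produced by a point stress. For $y'\in\mathbb T$, let
\[
\mathsf b=\Delta^{-1}\pa_y\pa_z^2(\delta_{y'}\cos2lz)\in L^2,\qquad \mathsf g(\tau)=-\int_0^\tau e^{(\tau-\tau')\Delta}\big(U'e^{\tau'\Delta}\mathsf b\big)d\tau' .
\]
Define $\mathcal G_l$ by $\mathsf g(\tau,0,z)=\mathcal G_l(\tau,y')\cos2lz$. This function is bounded, continuous, and even in $y'$.

To evaluate it at $y'=\pi/2$, we may replace $\delta_{y'}$ by
\[
\tfrac12(\delta_{\pi/2}+\delta_{-\pi/2})=\tfrac1{2\pi}-\tfrac1\pi\cos2y+\tfrac1\pi\cos4y-\cdots .
\]
Then $\mathsf b$ contains only $\sin2y,\sin4y,\dots$, and the slowest mode of $\mathsf g$ is $\cos y$. Computing its coefficient gives
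\[
\lim_{\tau\to\infty}e^{(1+4l^2)\tau}\mathcal G_l(\tau,\tfrac\pi2)=\frac{l^2}{3\pi(l^2+1)} .
\]
Fix $\tau_*$ so large that $\mathcal G_l^*=\mathcal G_l(\tau_*,\frac\pi2)>0$ for all $l$ in the sum.

Let $M_1$ be large and let $k_l$ be distinct multiples of $k_*$; both will be fixed shortly. Let $u_{in}$ be the sum of the waves of Lemma \ref{wave} with wavenumbers $(k_l,l)$, translated by $z_l$. We multiply them by amplitudes $A_l>0$ defined by
\[
A_l^2\|\zeta_l\|^2_{L^2_tL^2}=4M_1\nu^{3/2}\gamma_l/\mathcal G_l^* .
\]
The $A_l$ are bounded as $\nu\to0$, so $u_{in}$ has the required size for some $M=M(M_1,k_l)$. By \eqref{lin1}, $v^3-\zeta=\La\pa_yv^2$ is $O(\nu^{7/8})$ in $L^2_tL^2$. Hence $\mu\le C_2M_1\nu^{3/2}$ for small $\nu$, where $C_2$ depends on neither $M_1$ nor the $k_l$.

We now fix the constants in order. Put $K_1=2CC_2$, with $C$ from Proposition \ref{main}(ii), and take $\kappa$ from Lemma \ref{unst}. Choose $M_1\ge\max\{\kappa^{-1},2/\im\omega_0\}$. Then choose $k_*$ with $C_2M_1\le c_1k_*^{1/2}$.

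By Proposition \ref{main}, the solution is global. With $\delta=M_1\nu^{1/2}$, the function $g=W(\tau_*/\nu)/\delta$ satisfies $\|g\|_*\le K_1$. By (i), (iv), \eqref{bb} and Lemma \ref{stress}, the force on $b^2$ is $\Delta^{-1}\pa_y\pa_z^2\overline{\zeta^2}$, up to an error $o(\nu^{3/2})$ in $L^1_tL^2_yH^2_z$. Since the $k_l$ are distinct,
\[
\overline{\zeta^2}=\tfrac14\sum_lA_l^2|\zeta_l(t,y)|^2\big(1-\cos2l(z-z_l)\big).
\]
By Lemma \ref{wave} and the weight $e^{at}$ in \eqref{lin1}, the measure $\nu^{-3/2}|\zeta_l|^2dt\,dy$ concentrates at $\nu t=0$, $y=\pm\pi/2$. Using \eqref{W2} for the nonlinear part of $W$, we obtain
\[
W(\tau_*/\nu,0,z)=-\frac1{4\nu}\sum_lA_l^2\|\zeta_l\|^2_{L^2_tL^2}\,\mathcal G_l^*\cos2l(z-z_l)+o(\nu^{1/2})
\]
in $C^1_z$. In other words, $g(0,\cdot)\to g_0$ in $C^1$, and Lemma \ref{unst} applies.

It remains to include $b$. By \eqref{en}, $\|\na(\lambda+L_W)^{-1}\|_{Y\to Y}\ls\nu^{-1/2}\delta^{-1}$ on $\pa D$. So \eqref{A3} and (iii) give $\|\cB(b)(\lambda+L_W)^{-1}\|\ls\nu^{5/72}$ there. The rank of the spectral projection for $D$ is therefore unchanged when $b$ is added. Thus $-L_{\bar u(\tau_*/\nu)}$ has an eigenvalue in $D$, and its real part is at least $\frac12\alpha\delta\im\omega_0\ge\nu^{1/2}$.
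\end{proof}

\section{Appendix}
\subsection{One-dimensional resolvent estimates}
We prove Lemma \ref{oneD}. By the shift $y\mapsto y+\pi$ and complex conjugation, we may assume $c\ge0$ when estimating at a fixed $c$. Then $\rho\simeq d+|y|$ on $[-\pi,\pi]$, and we replace $\rho$ by this Lipschitz weight. Put $K=(U-c-i\sigma)^{-1}$.

{\it Step 1: the multiplier $K$.} For $|y|\ge C_0d$, with $C_0$ large, we have $|K|\ls y^{-2}$. Moreover,
\[
\|K\|^2\ls(d\sigma)^{-1}.
\]
Indeed, if $c\ge1-h$, then $|K|\ls\rho^{-2}$. Otherwise $c=\cos y_0$ with $y_0\simeq d$, and $|U-c|\gtrsim d\,||y|-y_0|$. Treating the two regions of $y$ separately, we get
\begin{equation}\label{K1}
\rho|K|\ls d/\sigma,\qquad\rho^2|K|\ls d^2/\sigma,\qquad\|\rho K\|^2\ls d/\sigma .
\end{equation}
For $|y|\le C_0d$ we have $|\psi|^2\ls\min\{d,m^{-1}\}N(\psi)^2$. Also $\|\psi/\rho\|\ls\gamma_0^2N(\psi)$. Hence $\|\rho K\psi\|\ls d\sigma^{-1/2}\gamma_0N(\psi)$. Since $|K'|\ls\sigma^{-1}\rho|K|$, it follows that
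\begin{equation}\label{K2}
\cS(K\psi)\ls\gamma N(\psi).
\end{equation}

{\it Step 2: an interpolation inequality.} Let $\varrho=d$ or $\varrho=\rho$, and suppose that $(U-c)w=F+G$. We claim that
\begin{equation}\label{K3}
X:=\sigma^{1/2}d^{-1}\|\varrho w\|\ls h\|\na w\|+h^{-1}\|G\|_{-1}+\sigma^{1/2}d^{-1}\|\varrho KF\| .
\end{equation}
Write $w=K(F+G-i\sigma w)$, pair with $\sigma d^{-2}\varrho^2w$, and let $D=h\|\na w\|$. By \eqref{K1}, $|(\varrho^2K)'|\ls\varrho d^2\sigma^{-2}$. So the term with $G$ is $\ls h^{-1}\|G\|_{-1}(D+X)$. By Agmon's inequality, the last term is at most
\[
\sigma^2d^{-2}\|\varrho K\|\,\|w\|_\infty\|\varrho w\|\ls X^{3/2}D^{1/2}.
\]
Young's inequality gives \eqref{K3}.

{\it Step 3: proof of (a), (b), (d).} Let $e=0$, and let $A$ be the right side of (a). The imaginary part of $\langle H\theta,\theta\rangle$ gives $h^2\|\na\theta\|^2\ls A\,\cS(\theta)$. Apply \eqref{K3} with $\varrho=\rho$, counting $ih^2\Delta\theta$ as part of $G$. This gives $\cS(\theta)\ls h\|\na\theta\|+A$, and (a) follows. The term $e\theta$ adds only $C\eta\,\cS(\theta)$ to $A$.

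The first bound in (b) follows from (a), \eqref{K2} and
\[
H(K\psi)=\psi+(i\sigma+e)K\psi+ih^2\Delta(K\psi).
\]
For the second, let $\theta=H^{-1}\psi$. Then $H^{-1}U'\psi=U'\theta-ih^2H^{-1}[\Delta,U']\theta$, and $\|H^{-1}\|\ls\sigma^{-1}$ by (a).

For (d), let $\theta=H^{-1}f$. By (a), the solution of $\pa_tw+iUw=h^2\Delta w$, $w(0)=f$, decays faster than $e^{-|e|t}$. Its energy identity with weight $e^{|e|t}$ and Plancherel's theorem give
\[
h^2\int\|\na\theta\|^2dc\le\pi\|f\|^2+\eta h\int\|\theta\|^2dc .
\]
By \eqref{K3} with $\varrho=d$, $\sigma\|\theta\|^2\ls h^2\|\na\theta\|^2+\sigma\|Kf\|^2$. It remains to check that $\int\sigma|K|^2dc\ls1$ for each $y$. Let $\sigma_0$ be the value of $\sigma$ at $c=U(y)$. Then $|K|^{-1}\simeq|U-c|+\sigma_0$ and $\sigma\le\sigma_0+\sigma_0^{2/3}|U-c|^{1/3}$, which gives the bound.

{\it Step 4: the inviscid estimate.} For $0\le c\le3$ and $0<h\le1$, we claim that
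\begin{equation}\label{K4}
N(\phi)\ls N^*\big((\Delta+1+cK)\phi\big).
\end{equation}
Otherwise there is a sequence with $N(\phi_n)=1$ along which the right side tends to $0$. On the circle of length $2\pi/d_n$, define
\[
\Phi_n(\y)=d_n^{-1/2}\phi_n(d_n\y),\qquad Q_n=d_n^{-2}(\cos d_n\y-c_n),
\]
and put $\tau_n=\sigma_n/d_n^2$ and $\mu_n=d_n\sqrt{m_n^2-1}$. Along a subsequence, $c_n,d_n,\tau_n,\mu_n$ converge to $c,d,\tau,\mu$, where $\mu=\infty$ is allowed. Moreover $Q_n\to Q$ smoothly on compact sets, and $\Phi_n\to\Phi$ weakly in $H^1_{loc}$ and in $C^{1/4}_{loc}$, with $|\Phi|^2\ls\langle\y\rangle$.

The sets $\{Q_n\ge0\}$ are uniformly bounded. If $\tau=0$, then $Q(0)\ne0$ and the zeros of $Q$ are simple. Pairing with $\phi_n$ gives
\begin{equation}\label{K5}
\|\Phi_n'\|^2+\mu_n^2\|\Phi_n\|^2-c_n\int\frac{|\Phi_n|^2}{Q_n-i\tau_n}\longrightarrow0 .
\end{equation}
On a compact set, after a smooth cutoff, the last integral is controlled by the local $C^{1/4}$ norm of $|\Phi_n|^2$. Elsewhere its real part has a favourable sign. So if $\Phi=0$, then $\|\na\phi_n\|\to0$. Hardy's inequality then gives $\|\phi_n/\rho\|\ls|\Phi_n(0)|+\|\Phi_n'\|\to0$, a contradiction.

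We now show that $\Phi=0$. This is clear if $\mu=\infty$. If $c=0$, then $d\ge1$ and $\mu>0$, and it follows from \eqref{K5}. Let $c>0$. If $\tau>0$, use the imaginary part of \eqref{K5}. If $\tau=0$ and $Q(0)<0$, use the real part.

In the remaining case, $\tau=0$ and $Q$ has two simple zeros $\pm\y_0$. The imaginary part of \eqref{K5} gives $\Phi(\pm\y_0)=0$. Hence $\Phi/Q\in L^2_{loc}$, and the limit equation is
\[
\Phi''=\mu^2\Phi-c\,\Phi/Q .
\]
In particular $\Phi\in C^1$. On $\{Q<0\}$, the function $|\Phi|$ is convex, vanishes at $\pm\y_0$ and grows sublinearly, so it is zero. Thus $\Phi(\y_0)=\Phi'(\y_0)=0$. Just to the left of $\y_0$ we have $|\Phi''(\y)|\ls\sup_{[\y,\y_0]}|\Phi'|$, so $\Phi$ vanishes there. Uniqueness for the ODE gives $\Phi=0$ on $(-\y_0,\y_0)$.

{\it Step 5: proof of (c).} By (b), changing $e$ changes $N^*(H^{-1}U\phi)$ by $O(\eta)N(\phi)$. So we may take $e=0$. For $c\ge3$ we have $\|H^{-1}U\|\le\frac12$ and $\rho\simeq1$, and (c) is immediate.

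Let $0\le c\le3$. Put $q=-H^{-1}U\phi$, $g=\Delta\phi-q$ and $w=q+\phi$. Then
\[
(U-c)w+c\phi+ih^2\Delta q=0,\qquad\sigma^{1/2}\|w\|\ls N(\phi),
\]
the bound coming from (b). Pair the equation with $w$ and take imaginary parts. Since $\im\langle\phi,w\rangle=-\im\langle\phi,g\rangle$, we get
\[
h\|\na q\|\ls\big(N^*(g)N(\phi)\big)^{1/2}+hN(\phi).
\]
Let primes denote the quantities defined with $\kappa h$ in place of $h$, where $\kappa<1$. Then $N\ls N'$, $\sigma'\le\kappa^{2/3}\sigma$, and
\[
(\Delta+1+cK')\phi=g-iK'(h^2\Delta q+\sigma'w).
\]
By \eqref{K4} and the dual form of \eqref{K2},
\[
N(\phi)\ls N^*(g)+\kappa^{-1}h\|\na q\|+\kappa^{1/3}N(\phi).
\]
Fix $\kappa$ small, and then take $h$ small. This proves (c).\qed

\subsection{Product inequalities}
Let $j=2,3$, and let $u,v$ be divergence free with mean zero. Write $\|u\|_{Y^j_\infty}$ for the norm $Y^j$ with $L^2_y$ replaced by $L^\infty_y$, so that $\|u\|^2_{Y^j_\infty}\ls\|u\|_{Y^j}\|\na u\|_{Y^j}$. Then
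\begin{equation}\label{A1}
\|u\cdot\na v\|_{Y^j}\ls\|m^{j+\frac12}\na u^2\|\,\|\na v\|_{Y^j}+\|u\|_{Y^j_\infty}\|mv\|_{Y^j}+\|mu\|_{Y^j}\|v\|_{Y^j_\infty}.
\end{equation}
Indeed, for fixed $y$ the weights $\langle k\rangle m^j$ and $m^{j+1}$ define algebras, since $\sum m^{-4}<\infty$. For the term $u^2\pa_yv$, we use this together with $\|u^2\|_{L^\infty_y}\ls m^{-1/2}\|\na u^2\|$ on each horizontal mode. The other terms follow directly from the algebra property, except $u^1\pa_xv^i$ with $i=2,3$. For that term we use, at fixed $y$,
\[
\|m^{j+1}(u^1\pa_xv^i)\|\ls\|m^{j+1}u^1\|\,\|m^3v^i\|+\|m^2u^1\|\,\|m^{j+2}v^i\| .
\]

When $\bar u=0$, we have $\cB(We_1)u=\PP(W\pa_xu+(u^2W_y+u^3W_z)e_1)$. The product rule in $z$ gives
\begin{equation}\label{A2}
\begin{split}
\|\cB(We_1)u\|_{Y^j}\ls{}&\|W\|_{L^\infty_yH^3_z}\|mu\|_{Y^j}+|\pa_yW|_3\|m^{j+\frac12}\na u^2\|\\
&+1_{j=3}\|W\|_{L^\infty_yH^4_z}\|mu\|_{Y^2}.
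\end{split}
\end{equation}

Finally, on $\mathbb T^2$ we have $\|w\|_\infty\ls\|w\|_Z$ and $\|fg\|\ls\|f\|_{H^1_yL^2_z}\|g\|_{L^2_yH^1_z}$. Applying these inequalities to each term of Leibniz's rule, we get, for $\bar u=0$,
\begin{equation}\label{A3}
\|\cB(We_1)u\|_Y\ls\|W\|_Z\|\pa_xu\|_Y,\qquad\|\cB(b)u\|_Y\ls\|b\|_Z\|\na u\|_Y .
\end{equation}

\subsection{Regularization}
\begin{lemma}\label{reg}
Let $u$ solve \eqref{NS} on $[t-1,t]$, with $\|u\|\le1$ and $\int_{t-1}^t\|u\|_\infty^2\le C_1\nu$. Then, with constants depending on $C_1$,
\[
\|u_{\neq}(t)\|\ls\|u_{\neq}\|_{L^2(t-1,t;L^2)},\qquad\|u_{\neq}(t)\|_{H^6}\ls\nu^{-3}\|u_{\neq}(t)\|^{1/2}.
\]
\end{lemma}
\begin{proof}
Integration by parts and Moser's inequality give
\begin{gather*}
\tfrac d{dt}\|u_{\neq}\|^2\ls(1+\nu^{-1}\|u\|_\infty^2)\|u_{\neq}\|^2,\\
\tfrac d{dt}\|u\|^2_{H^j}+\nu\|\na u\|^2_{H^j}\ls(1+\nu^{-1}\|u\|_\infty^2)\|u\|^2_{H^j}.
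\end{gather*}
The first inequality and Gronwall's lemma give the first bound. Use the second for $j=0,\dots,12$ in turn, with the weight $(\nu t')^j$, where $t'$ is the time elapsed since $t-1$. This gives $\|u(t)\|_{H^{12}}\ls\nu^{-6}$, and interpolation gives the second bound.
\end{proof}

\end{document}
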